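\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2cm]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\liek}{\mathfrak{k}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\DeclareMathOperator{\TP}{TP}
\DeclareMathOperator{\Cont}{Cont}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\supp}{supp}
\newtheorem*{conjecture}{Conjecture}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{prop}{Proposition}[subsection]
\newtheorem{lemma}{Lemma}[subsection]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[subsection]
\newtheorem{example}{Example}[subsection]

\title{Translated points on toric prequantization spaces:\\ existence beyond the monotone case and optimal bounds}
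\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $V$ be the prequantization space of a closed integral symplectic toric manifold $M$. We exclude only an explicit exceptional family, which consists of certain projective bundles whose lines have area one. We prove that $V$ is orderable, that every contactomorphism in the identity component has a translated point for every contact form, and that for the standard form their number satisfies Givental's estimate. For monotone $M$ this estimate is Tervil's bound $N_M$, and we improve it to $2N_M$ when the Euler class is not primitive. Both bounds are attained for every $N_M\geq2$. In particular, Sandon's conjecture fails for the unit cotangent bundle of the round $3$-sphere. When $\dim M=4$, the exceptional family is exactly the set of cases in which existence and orderability fail.
\end{abstract}

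\section{Introduction and results}

\subsection{The main results}

Arnold's conjecture compares the fixed points of a Hamiltonian diffeomorphism with the critical points of a function. Sandon proposed a counterpart for a closed contact manifold $(V,\xi=\ker\alpha)$ with Reeb flow $R_t$. A point $y$ is an \textbf{$\alpha$-translated point} of a contactomorphism $\phi$ if $(\phi^*\alpha)_y=\alpha_y$ and $\phi(y)=R_s(y)$ for some $s$. It is a \textbf{discriminant point} if moreover $\phi(y)=y$. We write $\TP(V)$ for the least number of $\alpha$-translated points of an element of the identity component $\Cont_0(V,\xi)$.

\begin{conjecture}[\cite{San13}]
$\TP(V)$ is at least the minimal number of critical points of a function on $V$.
\end{conjecture}

Cant \cite{Can24} proved that $\TP(V)=0$ for the standard spheres of dimension at least $3$. Two questions remain: on which manifolds do translated points always exist, and how many must there be? The first seems closely related to \textbf{orderability}, that is, to the absence of contractible positive loops in $\Cont_0(V,\xi)$ \cite{EP00,HS24}.

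Throughout, $(M^{2d},\omega)$ is a closed integral symplectic toric manifold, and $\pr:(V,\alpha)\to M$ is its prequantization space. Thus $d\alpha=\pr^*\omega$ and the Reeb flow has period $1$. We denote by $k$ the divisibility of $[\omega]$ in $H^2(M;\Z)$ and by $N_M$ the minimal Chern number. Tervil \cite{Ter21} proved that $\TP(V)\geq N_M$ if $M$ is monotone, $k=1$ and $M\neq\C P^d$. He also showed that the algebraic step of his proof can fail without monotonicity.

Write the moment polytope as
$$\Delta=\{x\in\R^d \mid \ell_j(x):=\langle x,v_j\rangle+a_j\geq0,\ j=1,\dots,n\},$$
with one inequality for each facet, $v_j\in\Z^d$ primitive and $a_j\in\Z$. Set
$$\nu_j:=(v_j,a_j)\in\Z^{d+1},\qquad \delta:=\max_{x\in\Delta}\min_j\ell_j(x).$$

\begin{definition}
The polytope $\Delta$ is \textbf{exceptional} if, for every interior point $x$, the vectors $\nu_j$ for which $\ell_j(x)$ is minimal form part of a basis of $\Z^{d+1}$.
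\end{definition}

This is a very restrictive condition. By Lemma \ref{lem:bundle}, it forces an identity
\begin{equation}\label{eq:cayley}
\sum_{i\in I}\ell_i\equiv1
\end{equation}
for some set $I$ of facets. Then $k=1$, and $M$ is a $\C P^{|I|-1}$-bundle in which the lines of the fibres have area $1$.

\begin{example}
If $M$ is monotone, all the $\ell_j$ take the value $\delta=k/N_M$ at one point. So the only monotone exceptional case is the standard sphere over $\C P^d$. The product $S^2\times S^2$ with integer areas $a\leq b$ is exceptional exactly when $a=1<b$.
\end{example}

\begin{theorem}\label{thm:main}
Suppose that $\Delta$ is not exceptional.
\begin{enumerate}[(i)]
\item $(V,\xi)$ is orderable, and every $\phi\in\Cont_0(V,\xi)$ has a $\beta$-translated point for every contact form $\beta$ defining $\xi$.
\item $\TP(V)\geq k/\delta$.
\item If $M$ is monotone and $k\geq2$, then $\TP(V)\geq2N_M$.
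\end{enumerate}
\end{theorem}

By linear programming duality, $1/\delta$ is the maximum of $c_1/[\omega]$ over the non-zero classes that meet all toric divisors non-negatively. This is the ratio in Givental's fixed point theorem \cite{Giv95}. For monotone $M$ we have $k/\delta=N_M$, so (ii) contains Tervil's theorem.

Several cases were known. Sandon \cite{San13} treated real projective spaces. For lens spaces, (i) is due to Granja, Karshon, Pabiniak and Sandon \cite{GKPS21}, and (iii) is due to Allais \cite{All22}. Orderability of some non-primitive prequantizations of monotone toric manifolds appears in \cite{BZ15,GKPS21}. Bae, Kang and Kim \cite{BKK24}, following Albers and Kang \cite{AK23} and work of Albers, Shelukhin and Zapolsky, proved (i) for non-primitive Euler classes over bases, not necessarily toric, that satisfy a condition on the Chern numbers of spheres. We know of no earlier result covering the primitive non-monotone toric case, for instance $S^2\times S^2$ with areas $2$ and $3$.

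It is natural to hope that $N_M$ can be raised to the bound predicted by the conjecture. This is not possible.

\begin{theorem}\label{thm:sharp}
Let $N\geq2$ and $M=\C P^{N-1}\times\C P^{N-1}$, with lines of area $k$ in both factors, so that $N_M=N$. Then $\TP(V)=N$ if $k=1$, and $\TP(V)=2N$ if $k\geq2$.
\end{theorem}

For $k=1$, the manifold $V$ is an $S^{2N-1}$-bundle over $\C P^{N-1}$. It has $N$ cohomology classes of positive degree with non-zero product, so every function on $V$ has at least $N+1$ critical points. Hence Sandon's conjecture, even in its cup-length form, fails on an orderable manifold where translated points always exist. For $N=2$, $V$ is the unit cotangent bundle of the round $S^3$. Counterexamples to the degenerate Arnold conjecture were found recently in \cite{Jia26,Ope26,JY26}. A lift of such a map still has a whole circle of translated points over each fixed point. The new step is to collapse these circles.

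Finally, we show that the exceptional family cannot be dispensed with.

\begin{theorem}\label{thm:converse}
\begin{enumerate}[(i)]
\item If $\dim M=4$, the following are equivalent: $\Delta$ is exceptional; $\TP(V)=0$; $V$ is not orderable. This happens exactly for $\C P^2$ with lines of area $1$, and for the Hirzebruch surfaces with fibres of area $1$ other than the monotone $S^2\times S^2$.
\item In any dimension there is a constant $b_0$, depending only on the normal fan of $\Delta$, with the following property. If \eqref{eq:cayley} holds, and every edge on which all the $\ell_i$, $i\in I$, are constant has lattice length at least $b_0$, then $\TP(V)=0$.
\end{enumerate}
\end{theorem}

The non-orderability in (i) is an application of \cite{EKP06,HS24}. Hedicke and Shelukhin \cite{HS24} also construct contactomorphisms without translated points when $M$ has a subcritical polarization.

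\subsection{Overview of the paper and proof of the main theorem}

We state three propositions and deduce Theorem \ref{thm:main} from them. The scheme, a Lusternik--Schnirelmann argument combined with a Gysin sequence, comes from \cite{Giv95,Ter21}. We replace generating functions by a constrained action functional, in the spirit of \cite{For85}, and we use integer coefficients, as \cite{AK23,BKK24} do in Floer theory.

\subsubsection*{The spaces of loops}

Let $\liek=\{\lambda\in\R^n\mid\sum\lambda_jv_j=0\}$, $\liek_\Z=\liek\cap\Z^n$ and $\K=\exp\liek\subset\R^n/\Z^n$. The class $[\omega]$ is the linear form $p(\lambda)=\sum a_j\lambda_j$ on $\liek$. We have $p(\liek_\Z)=k\Z$, and $p(\lambda)=\sum\lambda_j\ell_j(x)$ for every $x$. Let $G\subset\K$ be the kernel of the character $\exp\lambda\mapsto p(\lambda)\bmod\Z$. Its identity component is $\K_0=\exp\liek_0$, where $\liek_0=\ker p$.

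Put $P(z)=\pi(|z_1|^2,\dots,|z_n|^2)$. For a loop $z(t)=\sum_l z^le^{2\pi ilt}$ in $\C^n$, put $A(z)=\pi\sum_l l|z^l|^2$. Define
$$Y=\Big\{z\in L^2(\R/\Z,\C^n)\ \Big|\ \int_0^1\langle P(z(t)),\lambda\rangle\,dt=p(\lambda)\text{ for all }\lambda\in\liek\Big\}.$$
Let $Y_r\subset Y$ consist of the loops whose Fourier modes lie in $[-r,r^2]$. It is a closed manifold on which $\K$ acts freely. Set
$$O_r(c)=\{z\in Y_r\mid A(z)<c\}/G.$$
The coordinate characters define line bundles, whose Chern classes $u_1,\dots,u_n$ give a ring homomorphism $\Z[u]\to H^*(O_r(c);\Z)$. Let $\I$ and $\I_0$ be the ideals of $\Z[u]$ generated by the components of $\sum u_jv_j$ and of $\sum u_j\nu_j$ respectively. Choose an integral linear form $p_0$ with $kp_0\equiv\sum a_ju_j$ modulo $\I$. We write $u^{r+m}=\prod_j u_j^{r+m_j}$.

\subsubsection*{The three propositions}

Let $\widetilde V\to V$ be the $k$-fold cover given by the prequantization of $\omega/k$. Consider a smooth family $\{\phi_t^\sigma\}_{t\in[0,1]}$, $\sigma\in[0,1]$, of contact isotopies of $V$ starting at the identity, with Hamiltonians $h^\sigma$. Call $\sigma$ \textbf{singular} if the time-one map of the lifted isotopy of $\widetilde V$ has a discriminant point. The family has \textbf{length} $L$ if there are exactly $L$ singular parameters, each with finitely many such points.

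\begin{prop}\label{prop:cover}
Suppose that the family has length $L$. Let $c=\min h^1$, and let $m\in\liek_\Z$ satisfy $p(m)\geq\max h^0$. For all large $r$, the classes $u_j^Lu^{r+m}$, $j=1,\dots,n$, and $p_0^{\lceil L/2\rceil}u^{r+m}$ vanish in $H^*(O_r(c);\Z)$.
\end{prop}

\begin{prop}\label{prop:kernel}
The kernel of $\Z[u]\to H^*(O_r(c);\Z)$ is generated by $\I_0$ and by monomials $u^\mu$, each of which satisfies one of two conditions:
\begin{itemize}
\item $\mu_j>r^2$ for some $j$;
\item there is $m'\in\liek_\Z$ with $p(m')\geq c$ and $\mu_j\geq r+m'_j$ for all $j$.
\end{itemize}
\end{prop}

An \textbf{admissible valuation} is a ring homomorphism from $\Z[u]/\I_0$ to a field with a real non-Archimedean valuation, such that $\val(u_j)=\ell_j(x)$ for all $j$, for some interior point $x$ of $\Delta$. The valuation may be non-trivial on $\Z$. This is essential: for $S^2\times S^2$ with areas $2$ and $3$, every admissible valuation restricts to a $2$-adic one on $\Q$.

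\begin{prop}\label{prop:val}
If $\Delta$ is not exceptional, there is an admissible valuation.
\end{prop}

\subsubsection*{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix an admissible valuation, with point $x$. It is non-negative on $\Z[u]$. Given a family of length $L$, choose $m$ with $\max h^0\leq p(m)<\max h^0+k$. We have $\val(u^{r+m})=r\sum_j\ell_j(x)+p(m)$. By Proposition \ref{prop:kernel}, every element of the kernel has valuation at least
$$\min\Big(r^2\min_j\ell_j(x),\ r\sum_j\ell_j(x)+c\Big),$$
and for large $r$ the second term is the smaller one. Since $\min_j\ell_j(x)\leq\delta$, Proposition \ref{prop:cover} gives
\begin{equation}\label{eq:key}
L\,\delta\geq\min h^1-\max h^0-k.
\end{equation}
If $p_0$ has non-zero image, it also gives
\begin{equation}\label{eq:key2}
\lceil L/2\rceil\val(p_0)\geq\min h^1-\max h^0-k.
\end{equation}

(i) Suppose that there is a contractible positive loop. After iteration, its Hamiltonian is larger than $k$ everywhere. Let $g_t^\sigma$ be a homotopy of based loops from the constant loop to this one. The family $R_{t/2}g_t^\sigma$ has length $0$, which contradicts \eqref{eq:key}.

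Next, let $\phi_t$ be an isotopy whose time-one map $\phi$ has no $\beta$-translated point. We may assume that $\beta/\alpha>0$. If $R^\beta$ is the Reeb flow of $\beta$, the family $R^\beta_{\sigma Tt}\phi_t$ has length $0$. The conformal factors of $R^\beta_s$ with respect to $\alpha$ are bounded uniformly in $s$, so $\min h^1\to\infty$ as $T\to\infty$. This again contradicts \eqref{eq:key}.

(ii) Suppose that $\phi=\phi_1$ has a finite number $\#$ of $\alpha$-translated points, and consider the family $R_{\sigma Tt}\phi_t$. Here $\min h^1-\max h^0=T+O(1)$. The Reeb flow has period $k$ on $\widetilde V$, and the lift of $\phi$ commutes with the deck transformations. So each translated point of $\phi$ determines a single Reeb shift modulo $k$ on $\widetilde V$. Therefore $L\leq\#(T/k+1)$. Letting $T\to\infty$ in \eqref{eq:key} gives $\#\geq k/\delta$.

(iii) Let $q$ be a prime dividing $k$. The ring $\Z[u]/\I$ is the symmetric algebra of $\liek_\Z^*$, so its reduction modulo $q$ is a domain. Let $F$ be its field of fractions. The element $p_0$ is primitive in $\liek_\Z^*$. So is each $u_j$, because the $u_j$ of the facets missing a given vertex form a basis. Hence all these elements are non-zero in $F$, whereas $kp_0=0$. Map $u_j$ to $u_jt\in F(t)$, with the $t$-adic valuation normalized by $\val(t)=\delta$. By monotonicity this is admissible, and $\val(p_0)=\delta=k/N_M$. Now repeat the proof of (ii) with \eqref{eq:key2}.
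\end{proof}

Section \ref{sec:prelim} contains preliminaries. The three propositions are proved in Sections \ref{sec:constr}, \ref{sec:gysin} and \ref{sec:val}. Theorems \ref{thm:sharp} and \ref{thm:converse} are proved in Sections \ref{sec:few} and \ref{sec:none}.

\medskip
\noindent\textbf{Discussion.} Two questions are not settled here. We do not know whether $\TP(V)=0$ for every exceptional polytope when $\dim M\geq6$, since Theorem \ref{thm:converse}(ii) needs long edges. We also do not know whether the bounds $N_M$ and $2N_M$ are attained for every monotone toric manifold to which they apply.

\section{Preliminaries}\label{sec:prelim}

\subsection{Exceptional polytopes}

\begin{lemma}\label{lem:bundle}
If $\Delta$ is exceptional, then \eqref{eq:cayley} holds for some $I$. Whenever \eqref{eq:cayley} holds, the vertices of $\Delta$ are partitioned by faces, called \emph{fibres}, which are unimodular simplices with barycentric coordinates $(\ell_i)_{i\in I}$.
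\end{lemma}

\begin{proof}
Take $x$ with $\min_j\ell_j(x)=\delta$, and let $J$ be the set of indices attaining the minimum. By maximality, $0$ is a convex combination of the $v_j$, $j\in J$. Hence $(0,1)=\sum_Jc_j\nu_j$ with $c_j\geq0$. The $c_j$ are integers, since these $\nu_j$ are part of a basis. Thus $\sum c_j\ell_j\equiv1$. Vertices are lattice points, so each $\ell_j$ is at least $1$ at some vertex, and $c_j\in\{0,1\}$.

Assume \eqref{eq:cayley}. At a vertex, one $\ell_i$ with $i\in I$ equals $1$ and the others vanish. Let $T$ be the set of facets through this vertex that are not in $I$. The edge leaving the facet $i'\in I$ ends at a lattice point, where necessarily $\ell_{i'}=1$. So the face $\{\ell_j=0,\ j\in T\}$ is the required simplex.
\end{proof}

In particular, the normal fan is that of a $\C P^{|I|-1}$-bundle.

\subsection{Lifting contact isotopies}

We recall the set-up of \cite{BZ15,Ter21}. The torus $\K$ acts freely on
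$$\Sigma=\{z\in\C^n\mid P(z)=(\ell_1(x),\dots,\ell_n(x))\text{ for some }x\in\Delta\}.$$
We have $M=\Sigma/\K$, $V=\Sigma/G$ and $\widetilde V=\Sigma/\K_0$, and $\alpha$ is induced by $\lambda_{\rm std}=\frac12\sum(x_jdy_j-y_jdx_j)$. Since $\Delta$ is compact, there is $b\in\liek$ with positive entries and $p(b)=1$. Equivalently, $\sum b_j\nu_j=(0,1)$. The function $Q=\langle P,b\rangle$ equals $1$ on $\Sigma$. The cone $\R_{>0}\Sigma$ is the set of $z\neq0$ such that $P(z)$ annihilates $\liek_0$, and its quotient by $\K_0$ is the symplectization of $\widetilde V$.

Extend a contact Hamiltonian $h$ from $\Sigma$ to $\{Q=1\}$, using an equivariant tubular retraction and an invariant cutoff to interpolate with one of the values of $h$. Then extend it homogeneously with degree $2$. We get a $G$-invariant function $H$ on $\C^n$ with Lipschitz gradient, depending smoothly on parameters, such that
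\begin{equation}\label{eq:sandwich}
(\min h)\,Q\leq H\leq(\max h)\,Q.
\end{equation}
The flow $\Phi_t$ of $i\nabla H$ preserves the cone and induces the homogeneous lift of the contact isotopy. Therefore the points $z\in\R_{>0}\Sigma$ with $\Phi_1(z)\in\K_0z$ are those lying over discriminant points in $\widetilde V$.

\section{The constructions}\label{sec:constr}

Fix a family of length $L$, with lifts $H^\sigma$. Norms of loops are $L^2$-norms, and constants $C$ never depend on $r$.

\subsection{The action functional}

Let $D$ multiply the $l$-th Fourier mode by $l$, and let $\lambda\in\liek$ act on $\C^n$ as a diagonal matrix. Set
$$A_\sigma(z)=A(z)-\int_0^1H_t^\sigma(z(t))\,dt.$$
For $z\in Y$, the vector $(\pi\|z_j\|^2)_j$ equals $(\ell_j(x))_j$ for some $x\in\Delta$. Hence $\|\lambda z\|\geq|\lambda|/C$ for all $\lambda\in\liek$, and $|A_\sigma-A_{\sigma'}|\leq C|\sigma-\sigma'|$ on $Y$. The normal space to $Y$ at $z$ is $\liek z$. For $z\in Y\cap H^1$, the norm of the gradient of $A_\sigma|_Y$ is therefore
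$$\varrho_\sigma(z)=\min_{\lambda\in\liek}\|2\pi(D-\lambda)z-\nabla H^\sigma(z)\|.$$
Let $\mathcal C_\sigma=\{\varrho_\sigma=0,\ A_\sigma=0\}$. The lattice $\liek_{0,\Z}=\liek_0\cap\Z^n$ acts on $Y$ by $z(t)\mapsto\exp(tm)z(t)$. This action is isometric, commutes with $G$, and preserves $A_\sigma$ and $\varrho_\sigma$. It shifts the multiplier $\lambda$ by $m$.

\begin{lemma}\label{lem:crit}
Fix $\sigma$. The set $\mathcal C_\sigma$ is empty unless $\sigma$ is singular. For small $\rho>0$, its $2\rho$-neighbourhood in $Y$ admits a $G$-equivariant continuous map to $G$. Moreover, there is $\kappa>0$ such that $\varrho_\sigma(z)\geq2\kappa$ whenever $|A_\sigma(z)|\leq\kappa$ and $\operatorname{dist}(z,\mathcal C_\sigma)\geq\rho$.
\end{lemma}

\begin{proof}
Homogeneity gives
\begin{equation}\label{eq:euler}
\langle2\pi(D-\lambda)z-\nabla H^\sigma(z),z\rangle=2A_\sigma(z)-2p(\lambda).
\end{equation}
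So the multiplier of a loop $z\in\mathcal C_\sigma$ lies in $\liek_0$, and $z(t)=\exp(t\lambda)\Phi_t(z(0))$. The restriction of $P(z(t))$ to $\liek_0$ is constant in $t$ and has mean zero. Hence $z(0)$ lies in $\R_{>0}\Sigma$, over a discriminant point. The constraint $\int Q(z)\,dt=1$ fixes the scale of $z(0)$, and $z(0)$ determines $\lambda$ modulo $\liek_{0,\Z}$. Thus $\mathcal C_\sigma$ is a finite union of orbits of $G\times\liek_{0,\Z}$.

The $G$-orbits in $\mathcal C_\sigma$ are uniformly separated. Indeed, let $z,z'\in\mathcal C_\sigma$ and $|m|\to\infty$. Along a subsequence, $|m_j|\to\infty$ for some $j$ with $z_j\neq0$. The $j$-th component of $\exp(tm)z'$ then becomes orthogonal to $z_j$ in the limit. So the $2\rho$-neighbourhood is a disjoint union of tubular neighbourhoods of free $G$-orbits, which gives the equivariant map.

Finally, consider a sequence along which $A_\sigma$ and $\varrho_\sigma$ tend to $0$. By \eqref{eq:euler}, the multipliers satisfy $p(\lambda)\to0$. Since $\liek_{0,\Z}$ is cocompact in $\liek_0$, we may translate the loops so that the multipliers are bounded. The sequence is then bounded in $H^1$. A subsequence converges uniformly, hence in $H^1$ by the equation, to a point of $\mathcal C_\sigma$.
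\end{proof}

\subsection{Deformation of superlevel sets}

Truncation creates spurious critical points, whose modes are close to the ends of $[-r,r^2]$. We keep away from them by controlling
$$\tau(z)=\sum_{l<0}|l|\,|z^l|^2.$$

\begin{lemma}\label{lem:deform}
For each $\sigma$ there are $\epsilon>0$ and $C$ with the following property. For every $R$ and all large $r$, there are an equivariant homeomorphism $\eta$ of $Y_r$, equivariantly isotopic to the identity, and an invariant open set $U\subset Y_r$, such that
$$\eta\big(\{A_\sigma\geq-\epsilon,\ \tau\leq R\}\setminus U\big)\subset\{A_\sigma\geq\epsilon,\ \tau\leq C(1+R)\}.$$
The set $U$ admits an equivariant map to $G$, and it is empty unless $\sigma$ is singular.
\end{lemma}

\begin{proof}
Take $\rho$ and $\kappa\leq1$ from Lemma \ref{lem:crit}, and let $U$ be the $2\rho$-neighbourhood of $\mathcal C_\sigma$ intersected with $Y_r$. Choose $\epsilon$ with $2\sqrt\epsilon\leq\rho$ and $2\epsilon<\kappa^2$. Let $\Pi_r$ be the projection onto the modes in $[-r,r^2]$. The gradient of $A_\sigma|_{Y_r}$ is the Lipschitz vector field
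$$X(z)=2\pi(D-\lambda)z-\Pi_r\nabla H^\sigma(z),$$
where $\lambda\in\liek$ is determined by $X(z)\perp\liek z$. Let $\eta$ be the time-one map of $\chi(A_\sigma)X$, where $0\leq\chi\leq1$, $\chi=1$ on $[-\epsilon,\epsilon]$, and $\supp\chi\subset[-2\epsilon,2\epsilon]$. Along each trajectory,
$$\int_0^1\chi\|X\|^2\,ds\leq4\epsilon,\qquad\int_0^1\chi\|X\|\,ds\leq2\sqrt\epsilon\leq\rho.$$

Where $|A_\sigma|\leq1$ we have $\sum|l||z^l|^2\leq C(1+\tau)$. Pairing $X$ with $\lambda z$ then gives $|\lambda|\leq C(1+\tau)$, so that $\|Dz\|\leq C(\|X\|+1+\tau)$. Since $|d\tau/ds|\leq2\chi\|X\|\|Dz\|$, we obtain
$$\frac d{ds}\log(1+\tau)\leq C\chi\,(\|X\|^2+\|X\|).$$
Thus $1+\tau$ grows at most by a constant factor.

The part of $Y$ where $|A_\sigma|\leq1$ and $\tau\leq C(1+R)$ is bounded in $H^{1/2}$, hence precompact in $L^2$. On it, $(1-\Pi_r)\nabla H^\sigma(z)\to0$ uniformly. For large $r$ we therefore have $\|X\|\geq\varrho_\sigma-\kappa$ there.

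A trajectory starting in $\{A_\sigma\geq-\epsilon,\ \tau\leq R\}\setminus U$ stays at distance at least $\rho$ from $\mathcal C_\sigma$. If it remained below the level $\epsilon$, we would have $\|X\|\geq\kappa$ along it. Then $A_\sigma$ would increase by at least $\kappa^2>2\epsilon$, a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{prop:cover}}

Let
$$Z_m=\{z\in Y_r\mid z_j^l=0\text{ whenever }l<m_j\}.$$
On $Z_m$ we have $A\geq p(m)$, so $A_0\geq0$ by \eqref{eq:sandwich}. Also, $\tau$ is bounded on $Z_m$ independently of $r$.

The number $\epsilon$ in Lemma \ref{lem:deform} does not depend on $R$. So we can divide $[0,1]$ into finitely many intervals, on each of which all the functionals are $\epsilon(\sigma)$-close to a single $A_\sigma$. We can arrange that exactly $L$ of these reference parameters $\sigma$ are singular. Apply the lemma successively, and pull the sets $U$ back by the preceding homeomorphisms. For large $r$ we obtain invariant open sets $U_1,\dots,U_L$, each admitting an equivariant map to $G$, and a homeomorphism $\eta$ equivariantly isotopic to the identity, such that
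$$\eta\Big(Z_m\setminus\bigcup U_i\Big)\subset\{A_1\geq0\}\subset\{A\geq c\}.$$
Hence $\eta^{-1}(O_r(c))$ is covered by the sets $U_i/G$ and the complement of $Z_m/G$.

The class $u^{r+m}$ is the Euler class of a bundle with the section $(z_j^l)_{l<m_j}$, so it vanishes on the complement of $Z_m/G$. Each $u_j$ vanishes on $U_i/G$, where the principal $G$-bundle is trivial. It follows that $u_j^Lu^{r+m}$ vanishes on $\eta^{-1}(O_r(c))$, and so on $O_r(c)$.

The character of $G$ corresponding to $p_0$ takes values in the $k$-th roots of unity. Over $(U_i\cup U_{i'})/G$, its line bundle is therefore glued from two trivial bundles by a locally constant function. Such a function has a continuous logarithm, so $p_0$ vanishes on this union. Grouping the $U_i$ in pairs proves the last claim. This is the category weight argument of \cite{FH92}, used for lens spaces in \cite{All22}. \qed

\section{The Gysin sequence}\label{sec:gysin}

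\begin{proof}[Proof of Proposition \ref{prop:kernel}]
The quotient $X_r=Y_r/\K$ is the toric manifold obtained by repeating each coordinate of $\C^n$ exactly $r^2+r+1$ times. By the Danilov--Jurkiewicz theorem \cite{Dan78}, $H^*(X_r;\Z)$ is the quotient of $\Z[u]$ by $\I$ and by the monomials $\prod_{j\in J}u_j^{r^2+r+1}$, where $J$ runs over the sets of facets with empty intersection.

The function $A$ generates the rotation of loops, so it is Morse--Bott on $X_r$. A critical point solves $(D-\lambda)z=0$ with $\lambda\in\liek$, and $\lambda\in\liek_\Z$ because $\K$ acts freely. The critical manifolds are thus the non-empty sets
$$F_m=\{z\in Y_r\mid z_j^l=0\text{ for }l\neq m_j\}/\K,\qquad m\in\liek_\Z.$$
Each is the toric manifold of a face of $\Delta$, so its cohomology is even and generated by the $u_j$. We have $A=p(m)$ on $F_m$, and the negative normal directions are the coordinates $z_j^l$ with $l<m_j$.

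The section formed by these coordinates has zero set $Z_m/\K$. On this set $A\geq p(m)$, with equality exactly on $F_m$. Its relative Euler class therefore lies in $H^*(X_r,\{A<p(m)\})$. It restricts to the Thom class of the negative bundle of $F_m$, and to zero at the other critical manifolds of that level. Its image in $H^*(X_r)$ is $u^\mu$, where $\mu_j$ is the number of $l\in[-r,r^2]$ with $l<m_j$. Either $\mu_j\geq r+m_j$ for all $j$, or some $\mu_j$ exceeds $r^2$.

All Morse indices are even, so the exact sequences of the Morse filtration split into short ones. By induction on the critical levels, $H^*(X_r)\to H^*(\{A<c\})$ is onto, and its kernel is generated by the monomials just described, with $p(m)\geq c$.

Finally, $O_r(c)$ is a principal $\K/G$-bundle over $\{A<c\}\subset X_r$, with Euler class $\pm\sum a_ju_j$. By the Gysin sequence, the kernel of the pull-back is generated by this class. Together with $\I$, it generates $\I_0$.
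\end{proof}

\section{Valuations in the non-exceptional case}\label{sec:val}

Admissible valuations resemble the critical points of bulk-deformed potentials in \cite{FOOO11}, and being exceptional is a non-degeneracy condition in the spirit of \cite{Kou76}, imposed in all characteristics at once. We use the following theorem of Ratliff \cite{Rat74}. \emph{In a locally quasi-unmixed Noetherian ring, if an ideal of height $h$ is generated by $h$ elements, then every associated prime of its integral closure has height $h$.} It applies to localizations of finitely generated $\Z$-algebras that are domains.

\begin{proof}[Proof of Proposition \ref{prop:val}]
Let $\Lambda=\Z[u^m\mid m\in\liek_{0,\Z}]$ and $\OO=\Lambda[u_1,\dots,u_n]\subset\Z[u,u^{-1}]$. Since $\liek_{0,\Z}$ is the lattice of relations among the $\nu_j$, the ring $\OO$ is isomorphic to the semigroup algebra over $\Lambda$ of $\sum\Z_{\geq0}\nu_j$. The ideal $\m=(u_1,\dots,u_n)$ is prime of height $d+1$, with quotient $\Lambda$. The ideal $\mathfrak g=\I_0\OO\subset\m$ is generated by $d+1$ elements.

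\medskip\noindent\textbf{Step 1: a degenerate arc.}
For $y\in\R^{d+1}$ with all $\langle y,\nu_j\rangle>0$, let $J(y)$ be the set of indices minimizing $\langle y,\nu_j\rangle$. By assumption, for some $y$ the vectors $\nu_j$, $j\in J(y)$, are not part of a basis. Choose such a set $J=J(y)$ minimal for inclusion. We may take $y\in\Z^{d+1}$. If one of these vectors $\nu_j$ is outside the span of the others, then perturbing $y$ shows that $J\setminus\{j\}$ is again of the form $J(y')$.

If the vectors are dependent over $\Q$, minimality excludes such a $j$. So they satisfy a rational relation with no zero coefficient. If they are independent, every proper subfamily is part of a basis, whereas the whole family is dependent modulo some prime. A relation modulo this prime then has no zero coefficient.

In both cases there is a field $F$ and a relation $\sum_Jc_j\nu_j=0$ with all $c_j\in F^\times$. Put $c_j=1$ for $j\notin J$. Then $u_j\mapsto c_jt^{\langle y,\nu_j\rangle}$ defines a homomorphism $\OO\to F[[t]]$ for which
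\begin{equation}\label{eq:arc}
\mathfrak g\,F[[t]]\neq\m\,F[[t]].
\end{equation}
Let $\n\supset\m$ be the preimage of $(t)$.

\medskip\noindent\textbf{Step 2: a prime containing $\mathfrak g$ and one $u_j$ contains $\m$.}
The $\nu_j$ for which $u_j$ is not in this prime lie in a proper face of the cone spanned by all the $\nu_j$. The corresponding facets of $\Delta$ therefore have a common point, and these $\nu_j$ are part of a basis. The relation $\sum u_j\nu_j\equiv0$ now forces the remaining $u_j$ into the prime.

\medskip\noindent\textbf{Step 3: $\m\OO_\m$ is integral over $\mathfrak g\OO_\m$.}
By the valuative criterion, we must show that $\m$ and $\mathfrak g$ generate the same ideal in every valuation ring of $\operatorname{Frac}\OO$ containing $\OO_\m$. By Step 2, $\m$ is minimal over $\mathfrak g$, so we may assume that all $u_j$ have positive valuation. Let $J'$ be the set of indices of least valuation. Fix $j_0\in J'$, and let $\gamma_j$ be the residue of $u_j/u_{j_0}$ for $j\in J'$. If the two ideals differ, then $\sum_{J'}\gamma_j\nu_j=0$.

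Let $e$ be the rank of the lattice of relations among the $\nu_j$, $j\in J'$. The point $\gamma$ lies in a rational linear space of dimension $e$, and $\gamma_{j_0}=1$. So $\Q(\gamma)$ has transcendence degree at most $e-1$. On the other hand, for a relation $m$ supported in $J'$, the monomial $u^m$ is a unit. Hence $\sum m_j=0$, and $\gamma^m$ is the residue of $u^m$. The field $\operatorname{Frac}\Lambda\subset\OO_\m$ embeds in the residue field, so $e$ of these residues are algebraically independent. This is a contradiction.

\medskip\noindent\textbf{Conclusion.}
Suppose that $\m$ is the only minimal prime of $\mathfrak g$ contained in $\n$. By Ratliff's theorem, the integral closure of $\mathfrak g\OO_\n$ is $\m$-primary. By Step 3 it then contains $\m$, which contradicts \eqref{eq:arc}.

So there is another minimal prime $\mathfrak p\subset\n$ of $\mathfrak g$. By Step 2 it contains no $u_j$. Choose a discrete valuation ring dominating the Noetherian local domain $(\OO/\mathfrak p)_\n$. Then $0<\val(u_j)<\infty$ for all $j$, and $\val(u^m)=0$ for $m\in\liek_{0,\Z}$. Hence $\val(u_j)=\langle y',\nu_j\rangle$ for some $y'\in\R^{d+1}$. The last coordinate of $y'$ is $\sum b_j\val(u_j)>0$. After rescaling the valuation, $y'=(x,1)$ with $x$ in the interior of $\Delta$.
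\end{proof}

\section{Contactomorphisms with few translated points}\label{sec:few}

We start from a rotation whose translated points form $N^2$ circles, and merge them into $N$ points. Merging critical points within a level set goes back to Takens \cite{Tak68}, and is used for Hamiltonian fixed points in \cite{Jia26,JY26}.

\subsection{Slowing down a flow}

Let $S$ be a function on $M$ with finitely many critical values. Assume that its Hamiltonian flow has no non-constant orbit of period at most $s_0$, for some $s_0>1$. We also regard $S$ as a contact Hamiltonian on $V$.

\begin{lemma}\label{lem:slow}
Let $Z\subset\{S=0\}\subset V$ be a compact set containing all the critical points of $S$ on this level, and let $U$ be a neighbourhood of $Z$. There is a neighbourhood $U_0\subset U$ of $Z$ with the following property.

Suppose that $S'-S$ is compactly supported in $U_0$, and that $|S'|\leq C|dS'|$ on $U_0$. Then there is a contact Hamiltonian $H$, with $H-S$ supported in $U$, such that the translated points of its time-one map are exactly the critical points of $S'$. If $Z$, $U$ and $S'$ are Reeb invariant, $H$ can be taken Reeb invariant.
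\end{lemma}

\begin{proof}
Choose $\chi:V\to[0,1]$ supported in $U$ and equal to $1$ near $Z$, invariant in the invariant case. Choose $\eta>0$ such that $[-\eta,\eta]$ contains no non-zero critical value of $S$. Let $\theta>0$ be small. There is $\eta_0>0$ such that, for every small $\epsilon>0$, some function $f$ supported in $(-\eta,\eta)$ satisfies
$$|f|\leq\theta,\qquad f'\geq-\theta,\qquad f(c)=(1/\epsilon-1)c\quad\text{for }|c|\leq\epsilon\eta_0.$$
Define $H_1$ implicitly by $S=H_1+\chi f(H_1)$. Then $H_1=S$ where $\chi=0$ or $|S|\geq\eta$. On the set $U_0=\operatorname{int}\{\chi=1\}\cap\{|S|<\eta_0\}$, which does not depend on $\epsilon$, we have $H_1=\epsilon S$. Moreover,
$$dH_1=a\,(dS-f(H_1)\,d\chi),\qquad0<a\leq(1-\theta)^{-1}\leq s_0.$$
Project a time-one trajectory of $H_1$ to $M$ and reparametrize it by $s=\int a\,dt$. We get a curve of duration $s_1\leq s_0$ that solves the Hamiltonian equation of $S$, up to an error $O(\theta)$ supported in $E=\supp d\chi\cap\{|S|\leq\eta\}$.

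The compact set $\pr(E)$ contains no critical point of $S$. So an exact trajectory of duration $s_1\leq s_0$ that meets $\pr(E)$ has endpoints at distance at least $s_1/C$. By Gronwall's inequality, the error changes the endpoints by $O(\theta s_1)$. For small $\theta$, a trajectory of $H_1$ meeting $E$ therefore does not project to a closed curve. A trajectory missing $E$ projects to a closed curve only if it lies in a critical fibre of $S$.

Now put $H=\epsilon S'$ on $U_0$ and $H=H_1$ elsewhere. For trajectories missing $Z\cup\supp(S'-S)$, the above shows that the translated points are exactly the critical points of $S$ on non-zero levels.

For small $\epsilon$, every other trajectory $y(t)$ stays in a fixed compact subset of $U_0$. Let $\mu=|dS'(y(0))|$. The speed is at most $C\epsilon|dS'|$. By Gronwall's inequality, $y(t)$ and $dS'(y(t))$ differ from their initial values by $O(\epsilon\mu)$ in a chart. Let $g(t)$ be the logarithm of the conformal factor along $y$. The derivative of $(\pr y(t),g(t))$ is the image of $\epsilon\,dS'$ under a linear isomorphism $\Theta:T^*_yV\to T_{\pr y}M\oplus\R$ depending smoothly on $y$. Its total increment is thus
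$$\epsilon\,\Theta\,dS'(y(0))+O(\epsilon^2\mu).$$
For small $\epsilon$, this vanishes exactly when $\mu=0$.
\end{proof}

\subsection{Merging critical points}

Call a compact domain $B$ \textbf{adapted} to $S$ if, whenever $dS=c\nu$ at a point of $\partial B$ with outward conormal $\nu$, we have $cS>0$ at that point.

\begin{lemma}\label{lem:fill}
If $B$ is an adapted smooth ball, then $S$ can be modified in the interior of $B$ to a function $S'$ that has exactly one critical point in $B$ and satisfies $|S'|\leq C|dS'|$ on $B$.
\end{lemma}

\begin{proof}
Near each boundary point there is an outward vector field $X$ with $dS(X)=\kappa S$ for a positive function $\kappa$. Indeed, if $dS$ and $\nu$ are independent we can prescribe $dS(X)=S$, and otherwise any outward field works. Patch these fields together, and extend the resulting collar to polar coordinates $(\rho,\vartheta)$ on $B$. In the collar, $S=g(\rho,\vartheta)f(\vartheta)$, where $f=S|_{\partial B}$, $g>0$ and $\partial_\rho g>0$. Adaptedness also shows that $0$ is a regular value of $f$.

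Extend $g$ inwards, keeping both inequalities, so that it is a multiple of $e^{-1/\rho}$ near the centre. Then $S'=gf$ is smooth. Away from the centre, $\partial_\rho S'\neq0$ where $f\neq0$, and $d_\vartheta S'\neq0$ where $f=0$. Near the centre, $|\partial_\rho S'|=|S'|/\rho^2$.
\end{proof}

\begin{lemma}\label{lem:handle}
Let $B$ be adapted. Let $D$ be an embedded disc in the regular part of $\{S=0\}$ that meets $B$ transversally, exactly along $\partial D$. Attaching a thin handle with core $D$ gives an adapted domain.
\end{lemma}

\begin{proof}
Choose coordinates $(x,y,s)$ near $D$ with $S=s$ and $D=\{y=s=0\}$. Attach $\{|y|^2+s^2\leq\epsilon\}$, whose outward conormal is $\nu'=y\cdot dy+s\,ds$. If $ds=c\nu'$, then $cs=1$. At the corner, the conormal $\nu$ of $B$ is non-zero in the $x$-directions, so a convex combination of $\nu$ and $\nu'$ is proportional to $ds$ only if it equals $\nu'$. The condition is open, and therefore survives rounding the corner.
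\end{proof}

\subsection{Proof of Theorem \ref{thm:sharp}}

The lower bounds follow from Theorem \ref{thm:main}. Suppose first that $k=1$. Then $V$ is the quotient of $S^{2N-1}\times S^{2N-1}$ by $(z,w)\sim(e^{i\theta}z,e^{-i\theta}w)$. Index the coordinates by $\Z/N$, put $\zeta=e^{2\pi i/N}$, and let $\phi_0$ multiply $z_l$ by $\zeta^l$ and $w_l$ by $\zeta^{-l}$. Its translated points form the $N^2$ fibres over the toric fixed points. For $j=0,\dots,N-1$, set
$$S_j=\frac1N\sum_{l=0}^{N-1}l\,\big(|z_l|^2-|w_{l-j}|^2\big).$$
The time-one map of $S_j$ is $R_{-j/N}\phi_0$. Its non-constant orbits in $M$ have period at least $N/(N-1)$. Its critical set consists of the same $N^2$ fibres, and those on the zero level are
$$C_{l}^j=\{|z_l|=|w_{l-j}|=1\},\qquad l=0,\dots,N-1.$$

\medskip\noindent\textbf{Step 1: an adapted ball.}
Fix $j$. For $l\leq N-2$, let $D_l$ be the set of points
$$z=\sqrt{1-t}\,e^{i\theta}e_l+\sqrt t\,e_{l+1},\qquad w=\sqrt{1-t}\,e_{l-j}+\sqrt t\,e_{l+1-j},\qquad t\in[0,1],\ \theta\in\R.$$
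This is a disc in $\{S_j=0\}$ with boundary $C_l^j$ and centre on $C_{l+1}^j$. Define $D_{N-1}$ by the formula for $D_{N-2}$, with the factor $e^{i\theta}$ moved to the second term of $z$. It has boundary $C_{N-1}^j$, and it meets $D_{N-2}$ in the arc $\theta=0$. Put $Z_j=\bigcup_lD_l$.

In the standard Darboux chart at a toric fixed point of level zero, $S_j$ is a non-degenerate quadratic form. By Euler's identity, round tubes around the circles $C_l^j$ are adapted. Join these $N$ tubes by thin $1$-handles along the $N-1$ arcs $\theta=0$. The result is a handlebody whose fundamental group is freely generated by the circles.

What remains of the $D_l$ consists of $N$ disjoint smooth discs as in Lemma \ref{lem:handle}. Attach thin $2$-handles along them. The $l$-th attaching circle is homotopic to $C_l^j$ in the handlebody, and hence homotopic in its boundary to a parallel of $C_l^j$. This boundary has dimension at least $4$, so homotopic links in it are isotopic. The $2$-handles therefore cancel the $N$ circles. We have found an adapted ball that contains all the $C_l^j$ and lies in any prescribed neighbourhood of $Z_j$.

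\medskip\noindent\textbf{Step 2: merging one level.}
By Lemmas \ref{lem:slow} and \ref{lem:fill}, there is $\psi_j\in\Cont_0(V,\xi)$ such that the translated points of $\psi_j\phi_0$ are a single point $y_j$ near $Z_j$ and the circles $C_l^{j'}$ with $j'\neq j$. Namely, $\psi_j=R_{j/N}\phi^1_H\phi_0^{-1}$, where $H$ is given by Lemma \ref{lem:slow}. It is supported in an arbitrarily small compact neighbourhood $K_j$ of $R_{j/N}(Z_j^+)$, where
$$Z_j^+=\bigcup_{t\in[0,1]}\phi_{S_j}^t(Z_j),$$
and we may assume that $\phi_0(y_j)\in K_j$. The same holds if $Z_j$ is replaced by its image under any diffeomorphism preserving $S_j$, such as a Reeb translation.

\medskip\noindent\textbf{Step 3: separating the supports.}
The moment image of $Z_j^+$ is the union of the diagonals joining the vertices $(l,l-j)$ and $(l+1,l+1-j)$, for $l\leq N-2$. If $N\geq3$, these diagonals lie in distinct square faces, and the images for different $j$ are disjoint.

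If $N=2$, the two diagonals cross at the centre of the square. On the torus $T^3$ over the centre, use the coordinates
$$a=\tfrac1{2\pi}\arg(z_0w_0),\qquad b=\tfrac1{2\pi}\arg(z_1w_1),\qquad q=\tfrac1{2\pi}\arg(w_0\bar w_1)$$
in $\R/\Z$. Both $Z_0$ and $Z_1$ meet $T^3$ in $\{q=0,\ a=0\text{ or }b=0\}$. The flow of $S_0$ fixes $a$ and $b$, and adds $t/2$ to $q$. The flow of $S_1$ fixes $a-q$ and $b+q$, and subtracts $t/2$ from $q$. After a Reeb translation of $Z_1$, we have
$$R_{1/2}(Z_1^+)\cap T^3=\{q\in[-\tfrac12,0],\ a-q=\tfrac14\text{ or }b+q=\tfrac14\}.$$
Let $f=\epsilon(\sin2\pi a+\sin2\pi b)$, cut off near $T^3$ by a function of the moment map. It is invariant under the flow of $S_0$, so $y\mapsto\phi_{S_0}^{2f(y)}(y)$ is a diffeomorphism preserving $S_0$. Replacing $Z_0$ by its image gives
$$Z_0^+\cap T^3=\{q-f\in[0,\tfrac12],\ a=0\text{ or }b=0\}.$$
For small $\epsilon$, a common point of the two sets has either $q$ near $0$ and $f\leq0$, or $q$ near $-\frac12$ and $f\geq0$. In the first case $(a,b)$ is near $(\frac14,0)$ or $(0,\frac14)$, where $f>0$. In the second it is near $(-\frac14,0)$ or $(0,-\frac14)$, where $f<0$. So the two sets are disjoint.

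\medskip\noindent\textbf{Conclusion.}
We may now take the $K_j$ pairwise disjoint. Put $\phi=\psi_0\cdots\psi_{N-1}\phi_0$. Near a point of $\phi_0^{-1}(K_j)$, the map $\phi$ equals $\psi_j\phi_0$. Near all other points it equals $\phi_0$. Since $C_l^j\subset\phi_0^{-1}(K_j)$, the translated points of $\phi$ are exactly $y_0,\dots,y_{N-1}$.

\medskip
Suppose now that $k\geq2$. There is a Hamiltonian diffeomorphism of $M$ with exactly $N$ fixed points, and this statement does not depend on the scale of $\omega$. For $N=2$ it is Jiao's theorem \cite[Theorem 1.1]{Jia26}. For $N\geq3$, carry out Step 1 in $M$, using only balls around the fixed points and the $1$-handles. Then apply Steps 2 and 3 with the invariant version of Lemma \ref{lem:slow}; compare \cite{JY26}.

Lift this diffeomorphism to $V$. Near each fixed fibre, write $\alpha=d\theta+\lambda_{\rm std}$ on $\R/\Z\times B$, where $B$ is a ball with coordinate $w$. Compose the lift with the time-$\epsilon$ flow of $\chi(w)\cos2\pi\theta$, where $\chi$ is a cutoff equal to $1$ near $0$. Near $w=0$ this flow is $(\theta,w)\mapsto(g(\theta),\sqrt{g'(\theta)}\,w)$. Its conformal factor $g'$ equals $1$ at exactly two values of $\theta$, and at these values $w$ is not moved. So each fixed fibre carries two translated points, and for small $\epsilon$ there are no others. \qed

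\section{Contactomorphisms without translated points}\label{sec:none}

\subsection{Subcritically fillable prequantization spaces}

The next proposition refines the use of attracting and repelling sets in \cite{Can24,HS24}. Reeb chords between these sets are now unavoidable in general. We arrange instead that no trajectory joins the two ends of such a chord.

\begin{prop}\label{prop:subcrit}
If $(V,\xi)$ is the ideal boundary of $W\times\C$, where $W$ is a Weinstein manifold of finite type and dimension $2d\geq4$, then $\TP(V)=0$.
\end{prop}

\begin{proof}
\textbf{Step 1: the skeleton.} Present $W$ by handle attachments \cite{CE12}. In a handle of index $d$, the Liouville field is $p\partial_p$ plus the cotangent lift of $-q\partial_q$. Replace $-q\partial_q$ by $-\chi(|q|)q\partial_q$, where $\chi$ is non-decreasing, vanishes near $0$, and equals $1$ near the attaching region. This is a Liouville homotopy, so it does not change $(V,\xi)$.

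The skeleton $K$ is a finite union of isotropic submanifolds, and those of dimension $d$ are open cells. After rescaling $q$, each of these cells contains a closed unit disc $D$ such that $W$ contains $T^*D$ with its canonical Liouville form. Write $\frac12D$ for the disc of half the radius.

The symplectization of $V$ is $(W\times\C)\setminus(K\times0)$. The subset $K\times(\R\setminus0)$ projects to a compact isotropic complex $\Gamma\cong K\times\{\pm1\}$ in $V$, whose top cells are Legendrian.

\medskip\noindent\textbf{Step 2: a flow.} Let $\rho$ be a continuous function on $W$ that is homogeneous of degree $1$ for the Liouville flow, vanishes on $K$, and is smooth and positive elsewhere. Let $F(s,s')$ be a smoothing of $\max(s,s'/2)$ that is homogeneous of degree $1$, non-decreasing, at least as large as this maximum, and equal to $s$ for $s'\leq s$. With $z=x+iy\in\C$, put
$$H(w,z)=-y\sqrt{F(|z|^2,\epsilon\rho(w))}.$$
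This is a smooth homogeneous Hamiltonian on the symplectization. Let $\Phi_T$ denote its flow, and also the induced contact flow. Both $H$ and $s'=\epsilon\rho$ are conserved, and
$$\dot x\geq\sqrt F\geq\max\big(\sqrt{s'/2},\ \sqrt{|H|}\big).$$

Consider trajectories of duration $T\to\infty$ whose two endpoints stay in a compact set. The inequality forces $\rho\to0$ and $H\to0$. So the limits of the endpoints project to $\Gamma$.

The point $w$ moves only while $|z|^2<s'$, which lasts for a time at most $2\sqrt2$. During that time it follows the Hamiltonian field of $\rho$ multiplied by a factor $O(\epsilon)$. On $T^*D$ the function $\rho$ is homogeneous in $p$, so $\partial\rho/\partial p$ is bounded. Fix $\epsilon$ small. It follows that if the initial points converge into a disc $\frac12D$, then the limit of the final points lies in a disc $D$.

\medskip\noindent\textbf{Step 3: general position.} The projection $\pr$ immerses each stratum of $\Gamma$ in $M$. Let $g$ be a strict lift of a generic Hamiltonian diffeomorphism. By transversality and compactness,
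$$\mathcal P=\{(y_-,y_+)\in\Gamma\times\Gamma\mid\pr(y_-)=\pr(g(y_+))\}$$
is a finite set of pairs of points in top cells. A compactly supported isotopy of a top cell extends to a contact isotopy preserving $\Gamma$. So there are $\psi_\pm\in\Cont_0(V,\xi)$ preserving $\Gamma$ such that, for every $(y_-,y_+)\in\mathcal P$, the point $\psi_-(y_-)$ lies in the interior of a disc $\frac12D$, and $\psi_+^{-1}(y_+)$ lies in no disc $D$.

Suppose that $g\psi_+\Phi_T\psi_-$ has translated points $y_T$ for a sequence $T\to\infty$. The conformal factor of $\Phi_T$ at $\psi_-(y_T)$ is then bounded above and below, so Step 2 applies. Along a subsequence, $(y_T,\psi_+\Phi_T\psi_-(y_T))$ converges to a pair $(y_-,y_+)\in\mathcal P$. By Step 2, $\psi_+^{-1}(y_+)$ lies in a disc $D$. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:converse}}

(i) Let $\Delta$ be an exceptional polygon. By Lemma \ref{lem:bundle}, it is the standard triangle or a trapezoid of height $1$ with parallel sides of lengths $1\leq a\leq b$. In the second case $b\geq2$, since the unit square is not exceptional. We show that in all these cases $\TP(V)=0$ and $V$ is not orderable. Together with Theorem \ref{thm:main}, this proves the equivalence and the list.

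The triangle gives $S^5$, to which \cite{Can24} and \cite{EKP06} apply. For the trapezoid we use a subcritical polarization as in \cite{BC01}. Over $\C P^1$, the ample bundle
$$E=\OO(a)\oplus\OO(1)\oplus\OO(b-1)$$
has the nowhere vanishing section $s=(0,X_0,X_1^{b-1})$, with quotient $\OO(a)\oplus\OO(b)$. Let $X$ be the bundle of one-dimensional quotients of $E$. As a section of $\OO_X(1)$, $s$ vanishes along $M$, and the normal bundle of $M$ has Chern class $[\omega]$. So $V$ is the contact boundary of the Stein manifold $X\setminus M$.

Equip $E$ with a sum of positively curved metrics. The exhausting plurisubharmonic function $-\log\|s\|^2$ restricts to $\log(1+|\zeta|^2)+\mathrm{const}$ on each fibre $\C^2$. Its Hessian at a critical point is therefore positive on a real $4$-dimensional subspace. A small Morse perturbation has all indices at most $2$, so $X\setminus M$ is subcritical.

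By Cieliebak's splitting theorem \cite[Theorem 14.16]{CE12}, $V$ is the ideal boundary of $W\times\C$ for a $4$-dimensional Weinstein manifold $W$ of finite type. Such boundaries are not orderable by \cite{HS24}, and $\TP(V)=0$ by Proposition \ref{prop:subcrit}.

\medskip
(ii) Let $e=|I|-1$. For a fibre $\{\ell_j=0,\ j\in T\}$, put $\ell_T=\sum_{j\in T}\ell_j$. Any vertex outside this fibre is joined to it by an edge path along which $\ell_T$ decreases. The last edge has length at least $b_0$, so $\ell_T\geq b_0$ at that vertex. It follows that the regions $\{\ell_T<b_0/2\}$ of the different fibres are disjoint, and that each is the product of the fibre with a simplex. Over such a region,
$$V=S^{2e+1}\times\{w\in\C^{d-e}\mid\pi|w|^2<b_0/2\},\qquad\alpha=\alpha_{\rm std}+\lambda_{\rm std},$$
and the Reeb flow fixes $w$.

Let $\phi_0$ be a strict lift of a generic element of the torus, chosen in terms of the fan only. It has no translated point outside these regions. Inside each of them, $\phi_0(z,w)=(R_sA_1z,A_2w)$. Here $A_1$ and $A_2$ are diagonal unitary matrices depending only on the fan, and $1$ is not an eigenvalue of $A_2$.

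By \cite{Can24}, some $\psi\in\Cont_0(S^{2e+1})$ has no translated point. Let $h_t$ generate $\psi A_1^{-1}$. Let $\chi$ be a cutoff equal to $1$ near $0$ and supported in $[0,\frac12)$. In each region, compose $\phi_0$ with the time-one map of
$$h'_t(z,w)=\chi(\pi|w|^2/b_0)\,h_t(z).$$
On $\{w=0\}$ the result is $\psi R_s$, which has no translated point. The $w$-component of the contact vector field of $h'$ is $\frac12(Rh')w+i\nabla_wh'$, where $R$ is the Reeb field. So the composition sends $w$ to $c\,e^{i\theta}A_2w$, with $c>0$ and $|\theta|\leq C/b_0$, where $C$ depends only on the fan. For large $b_0$, this differs from $w$ whenever $w\neq0$. Hence there is no translated point at all. \qed

\end{document}
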